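# Mixing for progressions of every length in $\mathrm{SL}_d(\mathbb F_q)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Tao's conjecture that the progressions $x,xg,\dots,xg^{k-1}$ mix in $\mathrm{SL}_d(\mathbb F_q)$ with a power-saving error, for all $k$ and $d$ and in every characteristic. The result holds for all simply connected, absolutely almost simple groups of bounded rank over finite fields. The proof uses the arithmetic algebraic regularity lemma of Pillay and Stonestrom to pass from diagonalisable shifts $g$ to arbitrary shifts.

## 1. Introduction

Call a complex-valued function *bounded* if its absolute value is at most $1$. For bounded functions on a finite group $G$, put
$$\Lambda^*_{k,G}(f_0,\dots,f_{k-1})=\mathbb E_{g\in G}\Big|\,\mathbb E_{x\in G}\prod_{i=0}^{k-1}f_i(xg^i)-\prod_{i=0}^{k-1}\mathbb E f_i\,\Big|.$$
Gowers [Go] asked whether progressions mix in quasirandom groups. The best previous results are as follows.

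* For $k=3$, Tao [T] proved $\Lambda^*_{3,G}\ll_d q^{-\min(d-1,2)/8}$ for $G=\mathrm{SL}_d(\mathbb F_q)$. Peluse [P1] extended three-term mixing to finite simple groups, and Bhangale, Harsha and Roy [BHR] extended it to all quasirandom groups. See [S] for a recent account.
* For $k=4$ and $d=2$, Tao [T] proved an $o(1)$ bound, without a power saving, when $g$ is restricted to the elements diagonalisable over $\mathbb F_q$.

Tao conjectured [T, §1] that his power-saving theorem extends to all $k$. To my knowledge, unrestricted mixing in $\mathrm{SL}_d(\mathbb F_q)$ was not known, even qualitatively, for any $k\ge4$ and $d\ge2$. We prove the full conjecture.

**Theorem 1.** *For every $k\ge2$ there is $c_k>0$ with the following property. Let $\mathbf G$ be a simply connected, absolutely almost simple algebraic group of rank $\ell$ over $\mathbb F_q$, and let $G=\mathbf G(\mathbb F_q)$. Then for all bounded $f_0,\dots,f_{k-1}$,*
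$$\Lambda^*_{k,G}(f_0,\dots,f_{k-1})\ll_{k,\ell}q^{-c_k}.$$
*In particular this holds for $G=\mathrm{SL}_d(\mathbb F_q)$, $d\geq 2$.*

The bound passes to quotients, so it covers the finite simple groups of Lie type of bounded rank other than the Suzuki and Ree groups. We make no claim about general quasirandom groups.

Only a proportion $O_{k,\ell}(1/q)$ of the elements of $G$ have order less than $k$ (see (G3) below). Taking indicator functions therefore gives the following.

**Corollary 2.** *A subset of $G$ containing no progression $x,xg,\dots,xg^{k-1}$ with distinct terms has density $O_{k,\ell}(q^{-c'_k})$, where $c'_k>0$.*

**Method.** Pillay and Stonestrom [PS] show that a definable subset of a definable group over $\mathbb F_q$ has no Fourier structure beyond the cosets of a subgroup of bounded index. Our functions $f_i$ are arbitrary, but the set of diagonalisable shifts is definable. It therefore samples correctly any function of $g$ that is structured along tori.

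We show that if a minimal pattern fails to mix, then it fails for functions whose correlation is structured in this way as a function of $g$. This reduces the problem to diagonalisable shifts, which we treat using a root subgroup.

We also borrow the treatment of products of dual functions from Green and Tao [GT], the idea of concatenation from Tao and Ziegler [TZ], and degree lowering through dual functions from Peluse [P2]. Lemma 10 is analogous to self-correction in low-degree testing [RS].

## 2. Conventions and quoted results

We may assume that $k\ge3$ and that $q$ is large in terms of $k$ and $\ell$. All norms and inner products use probability measures. Implied constants may depend on $k$ and $\ell$, while exponents $c>0$ depend only on $k$.

For nonnegative quantities of size $O(1)$, write
$$A\preceq B\quad\text{if}\quad A\ll (B+q^{-1})^{c}.$$
Thus $A\preceq0$ means $A=O(q^{-c})$. The relation is transitive. By Jensen's inequality, uniform estimates of this kind can be averaged.

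A *torus* means $T=\mathbf T(\mathbb F_q)$, where $\mathbf T$ is a maximal torus of $\mathbf G$ defined over $\mathbb F_q$. Let $\nu_T$ be the law of $y^{-1}ty$ for uniform $t\in T$ and $y\in G$. Write $T^{(e)}=\{t^e:t\in T\}$.

**(G1)** Gluck [Gl] proved that $|\chi(g)|\ll q^{-1/2}\chi(1)$ for noncentral $g$ and nontrivial irreducible $\chi$. Consequently, for noncentral $g$,
$$\big|\mathbb E_{x,y}f(xy)f'(xgy)-\mathbb Ef\,\mathbb Ef'\big|\ll q^{-1/2}\|f\|_2\|f'\|_2 .$$

**(G2)** Nontrivial irreducible representations of $G$ have dimension $\gg q$ [LS]. Hence, by [Go, BNP], for all $\kappa,\theta:G\to\mathbb C$,
$$\mathbb E_y\big|\mathbb E_z\kappa(z)\theta(yz)-\mathbb E\kappa\,\mathbb E\theta\big|^2\ll q^{-1}\|\kappa\|_2^2\|\theta\|_2^2 .$$

The next two facts are standard structure theory; see [MT].

**(G3)** We have $|T|\asymp q^\ell$. For $0<|e|\le k$, the map $t\mapsto t^e$ has kernel of size at most $|e|^\ell$, and $t^e$ is regular for all but a proportion $O(1/q)$ of $t\in T$. The kernel bound holds for every $e\neq0$. All but a proportion $O(1/q)$ of $G$ is regular semisimple. Such an element lies in a unique maximal torus, which is its centraliser, and it has $O(1)$ conjugates in that torus. It follows that:

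* if $g\sim\nu_T$ and $0<|e|\le k$, then $g^e$ is regular with probability $1-O(1/q)$, and it takes each regular value with probability $O(1/|G|)$;
* the uniform measure on $G$ is within $O(1/q)$ in total variation of a convex combination of the measures $\nu_T$.

**(G4)** There are a torus $T_0$, a homomorphism $\alpha:T_0\to\mathbb F_q^\times$ whose image has index at most $2$, and a homomorphism $u:(\mathbb F_q,+)\to G$, such that $u(s)$ is noncentral for $s\neq0$ and
$$t\,u(s)\,t^{-1}=u(\alpha(t)s)\qquad(t\in T_0).$$
Indeed, take a maximal torus in a Borel subgroup, both defined over $\mathbb F_q$. The highest root $\alpha$, its coroot and its root subgroup are then defined over $\mathbb F_q$. In $\mathrm{SL}_d$, the torus $T_0$ is diagonal and $u(s)=1+sE_{1d}$.

**(PS)** We use the abelian case of the Fourier form of the theorem of Pillay and Stonestrom [PS, §1]. *Let $H$ be an abelian group and $D\subseteq H$, both definable in $\mathbb F_q$, with parameters, by formulas of length at most $M$. Then there is a subgroup $H_0\le H$ of index $O_M(1)$ such that, on every coset of $H_0$, all nontrivial Fourier coefficients of $1_D$ are $O_M(q^{-1/8})$.*

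## 3. Gowers norms and structured functions

Let a finite abelian group $S$ act on a finite set $\Omega$, and let $S_1,\dots,S_r$ be subgroups. For $h\in\prod S_j$ and $\omega\in\{0,1\}^r$, write $h^\omega=\prod h_j^{\omega_j}$. With $\mathcal C$ denoting complex conjugation, put
$$\Delta_h\phi(p)=\prod_\omega\mathcal C^{|\omega|}\phi(h^\omega p),\qquad \|\phi\|_{S_1,\dots,S_r}^{2^r}=\mathbb E_{h,p}\Delta_h\phi(p),$$
$$\mathcal D\phi(p)=\mathbb E_h\prod_{\omega\ne0}\mathcal C^{|\omega|+1}\phi(h^\omega p).$$
Then $\langle\phi,\mathcal D\phi\rangle=\|\phi\|_{S_1,\dots,S_r}^{2^r}$. When all $S_j=S$ we write $\|\phi\|_{U^r(S)}$.

We use three standard consequences of the Cauchy–Schwarz inequality.

* **(U1)** The Gowers inner product $\mathbb E_{h,p}\prod_\omega\mathcal C^{|\omega|}\phi_\omega(h^\omega p)$ has absolute value at most $\prod_\omega\|\phi_\omega\|_{S_1,\dots,S_r}$.
* **(U2)** If each $b_j$ is bounded and $S_j$-invariant, then $|\mathbb E\,\phi\, b_1\cdots b_r|\le\|\phi\|_{S_1,\dots,S_r}$.
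* **(U3)** The seminorm $\|\phi\|_{U^r(S)}$ does not decrease when $r$ increases or when $S$ is replaced by a subgroup.

**Lemma 3.** *Let $\phi,b,b_1,\dots,b_n$ be bounded.*

*(a) $\|\phi\,\overline{\mathcal Db}\|_{S_1,\dots,S_r}^{2^r}\le\|\phi\|_{S_1,\dots,S_r}$.*

*(b) If $r\ge2$, then*
$$\Big|\mathbb E\prod_i\mathcal Db_i\Big|\le\mathbb E_{v_1,\dots,v_n\in S_r}\Big\|\prod_ib_i(v_i\,\cdot)\Big\|_{S_1,\dots,S_{r-1}}.$$

*Proof.* In a product of dual functions, write the parameter of the $i$th factor as $hv^{(i)}$, where $h$ and the $v^{(i)}$ are independent and uniform in $\prod S_j$. This gives
$$\prod_i\mathcal Db_i(p)=\mathbb E_v\mathbb E_h\prod_{\omega\neq0}\mathcal C^{|\omega|+1}B_{\omega,v}(h^\omega p),\qquad B_{\omega,v}(p)=\prod_ib_i\big((v^{(i)})^\omega p\big).$$
The left side of (a) is the inner product of $\phi$ with a product of two dual functions, so (U1) proves (a).

For (b), fix $v$ and $h_r$. What remains is, up to conjugation, a Gowers inner product of order $r-1$. Its function at the vertex $0$ is a translate of $B_{(0,\dots,0,1),v}$. Apply (U1). ∎

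Now let a torus $T$ act on $\Omega$. A bounded function $F$ is **structured** if, for some $r=O_k(1)$,
$$|\mathbb E\,\phi F|\preceq\|\phi\|_{U^r(T)}\qquad\text{for all bounded }\phi .$$
This notion has three parameters: $r$, an exponent and a constant. In each statement below, the parameters in the conclusion depend only on $k$, $\ell$ and those in the hypotheses, and $\ell$ affects only the constant. The statements are iterated $O_k(1)$ times. Families of structured functions always have uniform parameters.

The following properties are immediate.

* Bounded $T$-invariant functions are structured.
* Being structured is preserved by conjugation, by multiplication by bounded scalars, by averaging, and by composition with a permutation of $\Omega$ that commutes with $T$.
* A bounded function within $O(q^{-c})$ in $L^1$ of a structured function is structured.
* If $\Omega$ is partitioned into $T$-invariant sets and $F$ is structured on each, then $F$ is structured.

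**Lemma 4.** *(a) A product of two structured functions is structured, with the same $r$.*

*(b) Let $T^k=T_1\times\dots\times T_k$ act on $\Omega$, and suppose $F_j$ is structured for the action of $T_j$. Then for bounded $\phi$,*
$$|\mathbb E\,\phi F_1\cdots F_k|\preceq\|\phi\|_{T_1,\dots,T_1,\dots,T_k,\dots,T_k},$$
*where each $T_j$ occurs $r$ times.*

*Proof.* (a) If $F,F'$ are structured, then $|\mathbb E\phi FF'|\preceq\|\phi F'\|_{U^r}$. By Lemma 3(a),
$$\|\phi F'\|_{U^r}^{2^r}=\mathbb E\,\phi\,\overline{\mathcal D(\phi F')}\,F'\preceq\|\phi\,\overline{\mathcal D(\phi F')}\|_{U^r}\preceq\|\phi\|_{U^r}.$$

(b) The left side is
$$\preceq\|\phi F_2\cdots F_k\|_{U^r(T_1)}^{2^r}=\mathbb E_{h\in T_1^r}\,\mathbb E\,\Delta_h\phi\prod_{j\ge2}\Delta_hF_j .$$
By (a), each $\Delta_hF_j$ is structured for $T_j$. Induct on the number of factors and average over $h$. ∎

From now on $\Omega=G\times T\times G$, with $T$ acting by translation on the middle coordinate. For $f:G\to\mathbb C$, put $\tilde f(x,t,y)=f(xty)$.

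## 4. Two uniformity estimates

Let $X$ be the union of the conjugates of $T_0$, and let $\rho=|X|/|G|$. The measure $\nu_{T_0}$ is supported on $X$, so (G3) gives $\rho\gg1$. Each $g\in X$ has at least $|T_0|$ representations as $y^{-1}ty$. Hence
$$\nu_{T_0}(\{g\})\ge1/|G|\qquad(g\in X).\tag{1}$$

**Lemma 5.** *Let $f=1_X-\rho$. For every torus $T$ and every $r=O_k(1)$, we have $\|\tilde f\|_{U^r(T)}\preceq0$.*

*Proof.* The group $G$ is definable in $\mathbb F_q$ with complexity $O_\ell(1)$. So are $T$ and $T_0$, since each is the centraliser of a regular element. Hence so is $X$.

Fix $x,y\in G$ and $h\in T^j$, where $0\le j\le r$. The function $F(t)=\Delta_h\tilde f(x,t,y)$ is a linear combination, with $O(1)$ terms and coefficients $O(1)$, of indicators of subsets of $T$ of complexity $O(1)$.

Choose $N=O(1)$ divisible by every index that (PS) can produce for these sets, and let $T'=T^{(N)}$. This subgroup has index $O(1)$ in $T$ and lies in every subgroup supplied by (PS). Thus $\widehat F(\chi)=O(q^{-1/8})$ for every character $\chi$ of $T$ that is nontrivial on $T'$. It follows that on each coset of $T'$, all nontrivial Fourier coefficients of $F$ are $O(q^{-1/8})$. By Parseval's identity,
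$$\|F\|_{U^2(T')}^4\le\|F\|_{U^1(T')}^2+O(q^{-1/4}).$$
Averaging over $x,y$ and $h\in(T')^j$ gives $\|\tilde f\|_{U^{j+2}(T')}\preceq\|\tilde f\|_{U^{j+1}(T')}$. By (U3),
$$\|\tilde f\|_{U^r(T)}\le\|\tilde f\|_{U^r(T')}\preceq\|\tilde f\|_{U^1(T')}^2=\mathbb E_{h\in T'}\mathbb E_{x,y}f(xy)\overline{f(xhy)}.$$
Only a proportion $O(1/q)$ of $T'$ is central, so the last expression is $O(q^{-1/2})$ by (G1). ∎

The second estimate concerns the affine line. Let $Z=\alpha(T_0)\le\mathbb F_q^\times$. For functions $\tau_\omega$ on $\mathbb F_q$, put
$$L_r\big((\tau_\omega)_\omega\big)=\mathbb E_{x,v\in\mathbb F_q}\mathbb E_{h\in Z^r}\prod_{\omega\in\{0,1\}^r}\mathcal C^{|\omega|}\tau_\omega(x+vh^\omega),\qquad[\tau]_r^{2^r}=L_r(\tau,\dots,\tau).$$
This is the Gowers inner product of the functions $\tau_\omega(x+v)$ for the action of $Z$ on $v$. Thus (U1) applies to it.

**Lemma 6.** *If $\tau$ is bounded, $\mathbb E\tau=0$ and $r=O_k(1)$, then $[\tau]_r\preceq0$.*

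*Proof.* We have $[\tau]_1^2=\|\tau\|_2^2/|Z|$. Let $r\ge2$ and induct on $r$. Define a bounded function $D$ on $\mathbb F_q$ by $L_r(\phi,\tau,\dots,\tau)=\langle\phi,D\rangle$, where $\phi$ occupies the vertex $0$. Then $[\tau]_r^{2^r}\le\|D\|_2$.

For fixed $h$, let $\lambda_\omega(x,v)=x+vh^\omega$. For all but a proportion $O(1/q)$ of $h$, we have $h^\omega\ne1$ for every $\omega\ne0$. In that case $\lambda_0$ maps each such $\ker\lambda_\omega$ onto $\mathbb F_q$. So (U2) gives
$$\|D\|_2^2=L_r(D,\tau,\dots,\tau)\le\|D\|_{U^{2^r-1}}+O(1/q).\tag{2}$$
Here and in the rest of this proof, $U^s$ refers to the additive group of $\mathbb F_q$. We claim that
$$\|D\|_{U^s}\preceq\|D\|_{U^{s-1}}\qquad(2\le s\le2^r-1).\tag{3}$$

Let $\Psi=\mathcal DD$ be the additive dual function of $D$ of order $s$. By (U1),
$$\|D\|_{U^s}^{2^s}=\langle\Psi,D\rangle=L_r(\Psi,\tau,\dots,\tau)\le[\Psi]_r.$$
In $\mathbb F_q^2$, take $S_1=\dots=S_{s-2}=\mathbb F_q\times\{0\}$ and $S_{s-1}=S_s=\mathbb F_q^2$. Each $\lambda_\omega$ maps each $S_j$ onto $\mathbb F_q$. Hence $\Psi\circ\lambda_\omega$ is the dual function of $D\circ\lambda_\omega$ for these subgroups. Lemma 3(b) and Jensen's inequality give
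$$[\Psi]_r^{2^{r+s-1}}\le\mathbb E_{h\in Z^r}\,\mathbb E_{n\in\mathbb F_q^{s-2}}\,\mathbb E_{p\in\mathbb F_q^2}\prod_\omega\mathcal C^{|\omega|}\Big(\mathbb E\,\Delta_{\lambda_\omega(p)}\Delta_nD\Big).$$
Put $W_n(\xi)=|\widehat{\Delta_nD}(\xi)|^2$ for $\xi\in\mathbb F_q$, so that $\sum_\xi W_n(\xi)\le1$. By Fourier expansion, the right side equals
$$\mathbb E_n\sum_{(\xi_\omega)}\prod_\omega W_n(\xi_\omega)\;\mathbb P_h\Big(\sum_\omega(-1)^{|\omega|}\xi_\omega=\sum_\omega(-1)^{|\omega|}\xi_\omega h^\omega=0\Big).$$
A nonzero multilinear polynomial vanishes on at most a proportion $r/|Z|$ of $Z^r$. So the nonzero tuples $(\xi_\omega)$ contribute $O(1/q)$. The zero tuple contributes at most $\mathbb E_nW_n(0)=\|D\|_{U^{s-1}}^{2^{s-1}}$. This proves (3).

By (2) and (3), $[\tau]_r\preceq|\mathbb ED|=|L_r(1,\tau,\dots,\tau)|$. Fix $h_r$ and apply (U1) of order $r-1$. The function at the vertex $0$ is $\overline{\tau(x+vh_r)}$, so $|\mathbb ED|\le[\tau]_{r-1}\preceq0$. ∎

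## 5. Replacing arbitrary functions by structured ones

For $I\subseteq\{0,\dots,k-1\}$ and a torus $T$, put
$$\Lambda_{I,T}(f)=\mathbb E_{g\sim\nu_T}\mathbb E_{x\in G}\prod_{i\in I}f_i(xg^i).$$
We prove the following statement by induction on $|I|$.

> $\mathrm P(I,T)$: for all bounded $f_i$, we have $\Lambda_{I,T}(f)=\prod_{i\in I}\mathbb Ef_i+O(q^{-c})$.

It is trivial for $|I|\le1$, and it follows from (G1) and (G3) for $|I|=2$. **In this section we fix $T$ and $I$ with $|I|\ge3$, and assume $\mathrm P(J,T)$ for all $J\subsetneq I$.** Write $\Lambda=\Lambda_{I,T}$ and $\|f\|_T=\|\tilde f\|_{U^k(T)}$.

**Lemma 7.** *For bounded $f_i$ and any $b\in I$, we have $|\Lambda(f)|\preceq\|f_b\|_T$.*

*Proof.* Write $\Lambda(f)=\mathbb E_{x,y}\mathbb E_{t,s\in T}\prod_if_i(xts^{i-b}y)$. The $i$th factor is invariant under $(t,s)\mapsto(th^{b-i},sh)$. By (U2), $|\Lambda(f)|$ is at most the seminorm of $\tilde f_b$ for the $r=|I|-1$ subgroups $T^{(b-i)}$, $i\ne b$.

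These subgroups have index $O(1)$. Expand their indicators in characters. The $2^r$th power of the seminorm becomes a sum of $O(1)$ terms
$$\mathbb E_{h\in T^r}\prod_j\chi_j(h_j)\;\mathbb E\,\Delta_h\tilde f_b .$$
Since $\chi_j(h_j)=\chi_j(th_j)\overline{\chi_j(t)}$, each term is a Gowers inner product of bounded functions. As $r\ge2$, the function at the vertex $(1,\dots,1)$ is still $\tilde f_b$. Apply (U1) and (U3). ∎

A *word of length $j$* is a map $w:T\to G$ of the form
$$w(t)=\gamma_1t^{e_1}\cdots\gamma_jt^{e_j},\qquad\gamma_i\in G,\quad e_i=\pm1 .$$
For $\psi:G\to\mathbb C$, put $\psi_w(x,t,y)=\psi(xw(t)y)$. Call a bounded $\psi$ **$n$-structured** if $\psi_w$ is structured, uniformly over all words of length at most $n$. Every bounded function is $0$-structured. We will only use $n\le k$.

For bounded $\psi$, define
$$\beta_\psi(z,y)=\mathbb E_{h\in T^k}\prod_{\omega\ne0}\mathcal C^{|\omega|+1}\psi(zy^{-1}h^\omega y),\qquad\psi^\sharp(z)=\mathbb E_y\beta_\psi(z,y).$$
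Both functions are bounded, and $\langle\psi,\psi^\sharp\rangle=\|\psi\|_T^{2^k}$.

**Lemma 8.** *If $\psi$ is $n$-structured and $w$ has length between $1$ and $n+1$, then $\Theta(x,t,y)=\beta_\psi(xw(t)y,\,y)$ is structured.*

*Proof.* Write $w(t)=w'(t)\gamma t^e$. For bounded $\phi$,
$$\mathbb E\,\phi\,\Theta=\mathbb E_{x,t,y,h}\;\phi(x,t,y)\prod_{\omega\neq0}\mathcal C^{|\omega|+1}\psi\big(xw'(t)\gamma\,t^eh^\omega y\big).$$
Let the $j$th factor $T_j$ of $T^k$ act on $\Omega\times T^k$ by $t\mapsto ts$, $h_j\mapsto h_js^{-e}$. These actions commute.

Suppose $\omega_j=1$. Fixing $t^eh_j$ and the $h_i$ with $i\ne j$ gives a $T_j$-invariant copy of $\Omega$. On this copy $t^eh^\omega$ is constant. So the factor indexed by $\omega$ is, up to conjugation, $\psi_{w'}(x,t,\gamma'y)$ for a constant $\gamma'$. Hence this factor is structured for $T_j$.

Assign each $\omega\ne0$ to some $j$ with $\omega_j=1$, and apply both parts of Lemma 4. Every $T_j$ acts on $\phi$ by translating $t$, so we obtain $|\mathbb E\phi\Theta|\preceq\|\phi\|_{U^{kr}(T)}$. ∎

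The function $\Theta$ depends on $y$ as well as on the point $xw(t)y$. The next two lemmas remove this dependence.

An **$n$-operator** is an operator of the form
$$K\psi(z)=\mathbb E_{g\sim\nu_T}\,\psi(zg^{b-a})\prod_{i\in I\setminus\{a,b\}}f_i(zg^{i-a}),$$
where $a\ne b$ lie in $I$ and the displayed $f_i$ are $n$-structured. Then $\Lambda(f)=\mathbb E\,f_a\,Kf_b$. The operator $K$ is a contraction on $L^2$ and on $L^\infty$. Its adjoint is also an $n$-operator: exchange $a$ and $b$, and conjugate the $f_i$.

Given a word $w$, we lift $K$ to functions on $\Omega$ in two ways:
$$K^R\Theta(x,t,y)=\mathbb E_{g\sim\nu_T}\,\Theta(x,t,yg^{b-a})\prod_{i\ne a,b}f_i\big(xw(t)yg^{i-a}\big),$$
$$K^L\Theta(x,t,y)=\mathbb E_{g\sim\nu_T}\,\Theta(xg^{b-a},t,y)\prod_{i\ne a,b}f_i\big(xg^{i-a}w(t)y\big).$$

**Lemma 9.** *Let $K$ be an $n$-operator and let $w$ have length between $1$ and $n+1$. If $\Theta$ is structured, then so are $K^R\Theta$ and $K^L\Theta$. In particular, $K$ preserves $j$-structured functions for every $j\le n+1$.*

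*Proof.* Put $F_i=(f_i)_w$. For bounded $\phi$,
$$\mathbb E\,\phi\,K^R\Theta=\mathbb E_g\mathbb E_{x,t,y}\,\Theta(x,t,yg^b)P_g(x,t,y),$$
where
$$P_g(x,t,y)=\phi(x,t,yg^a)\prod_{i\neq a,b}F_i(x,t,yg^i).$$
For each $g$, the function $\Theta(x,t,yg^b)$ is structured. Therefore
$$|\mathbb E\,\phi\,K^R\Theta|\preceq\mathbb E_g\|P_g\|_{U^r(T)}^{2^r}=\mathbb E_{h,x,t}\,\mathbb E_{g,y}\,\Delta_h\phi(x,t,yg^a)\prod_{i\ne a,b}\Delta_hF_i(x,t,yg^i).$$
The index $b$ has disappeared. Apply $\mathrm P(I\setminus\{b\},T)$ in the variable $y$, with $h,x,t$ fixed. The last expression becomes
$$\mathbb E_h\,\mathbb E_\Omega\,(\Delta_h\phi)\prod_{i\ne a,b}Q_{i,h}+O(q^{-c}),\qquad Q_{i,h}(x,t)=\mathbb E_y\Delta_hF_i(x,t,y).\tag{4}$$

We claim that each $Q_{i,h}$ is structured. Write $w(t)=w'(t)\gamma t^e$ and substitute $y\mapsto t^{-e}y$. This gives
$$Q_{i,h}(x,t)=\mathbb E_y\prod_\omega\mathcal C^{|\omega|}(f_i)_{w'}\big(x,\;th^\omega,\;\gamma(h^\omega)^ey\big).$$
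Since $w'$ has length at most $n$, each factor is a structured function of $(x,t,y)$. By Lemma 4(a), so is the product. Its average over $y$ is an average of its translates in the $y$ coordinate, which proves the claim.

By Lemma 4(a) again, the absolute value of (4) is
$$\preceq\mathbb E_h\|\Delta_h\phi\|_{U^{r'}(T)}\preceq\|\phi\|_{U^{r+r'}(T)}$$
for some $r'=O_k(1)$. Hence $K^R\Theta$ is structured.

For $K^L$, apply $\mathrm P(I\setminus\{b\},T)$ in the variable $x$ instead. Write $w(t)=\gamma t^ew''(t)$ and substitute $x\mapsto xt^{-e}\gamma^{-1}$. Then
$$\mathbb E_x\Delta_hF_i(x,t,y)=\mathbb E_x\prod_\omega\mathcal C^{|\omega|}(f_i)_{w''}\big(x(h^\omega)^e,\;th^\omega,\;y\big),$$
which is structured for the same reason. The rest of the argument is unchanged.

The last assertion follows from $K^R\psi_w=(K\psi)_w$. ∎

**Lemma 10.** *If $\psi$ is $n$-structured and $K_1,K_2$ are $n$-operators, then $K_1K_2\psi^\sharp$ is $(n+1)$-structured.*

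*Proof.* Let $w$ have length between $1$ and $n+1$, and let $\Theta$ be as in Lemma 8. By Lemmas 8 and 9, $K_1^RK_2^L\Theta$ is structured. It suffices to show that it is within $O(q^{-1/2})$ of $(K_1K_2\psi^\sharp)_w$ in $L^2(\Omega)$.

Fix $t$, and use the coordinates $z=xw(t)y$ and $y$, which are independent and uniform on $G$. Write $K_j\eta(z)=\mathbb E_{z'}\kappa_j(z,z')\eta(z')$. In these coordinates the two lifts act on a function $\beta(z,y)$ by
$$K_j^L\beta(z,y)=\mathbb E_{z'}\kappa_j(z,z')\beta(z',y),\qquad K_j^R\beta(z,y)=\mathbb E_{z'}\kappa_j(z,z')\beta(z',yz^{-1}z').$$
The first formula uses the conjugation invariance of $\nu_T$. Hence
$$K_1^RK_2^L\Theta=\mathbb E_{z''}\mathbb E_{z'}\,\kappa_1(z,z')\kappa_2(z',z'')\,\beta_\psi(z'',yz^{-1}z').\tag{5}$$

In the definition of each $K_j$, discard those $g$ for which $g^{b-a}$ is not regular. By (G3), this changes both (5) and $K_1K_2\psi^\sharp$ by $O(1/q)$ pointwise, and it makes $\kappa_j=O(1)$.

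Now fix $z,z''$ and apply (G2) to the average over $z'$, noting that $yz^{-1}$ is uniform. With an error $O(q^{-1/2})$ in $L^2$ of the variable $y$, we may replace $\beta_\psi(z'',yz^{-1}z')$ by its mean $\psi^\sharp(z'')$. Then (5) becomes $K_1K_2\psi^\sharp(z)$. ∎

**Proposition 11.** *Let $f_i$, $i\in I$, be bounded with mean zero. Then there are $k$-structured functions $f_i'$ of mean zero such that $|\Lambda(f)|\preceq|\Lambda(f')|$.*

*Proof.* It suffices to pass from $n$-structured functions of mean zero to $(n+1)$-structured functions of mean zero, and to do this $k$ times.

Let $\delta=|\Lambda(f)|$. Choose $a\neq b$ in $I$, let $K$ be the corresponding $n$-operator, and put
$$M=K^*K,\qquad\psi=M^2f_b,\qquad\eta=M\psi^\sharp.$$
By Lemma 9, $\psi$ is $n$-structured. By Lemma 10, $\eta$ is $(n+1)$-structured. By Lemma 9, so is $K\eta$.

We have $\langle Mf_b,f_b\rangle=\|Kf_b\|_2^2\ge\delta^2$. Since $M$ is positive semidefinite and $\|f_b\|_2\le1$, the spectral theorem and Hölder's inequality give
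$$\|K\psi\|_2^2=\langle M^5f_b,f_b\rangle\ge\delta^{10}.$$
The left side is the value of $\Lambda$ with $\overline{K\psi}$ in position $a$ and $\psi$ in position $b$. By Lemma 7,
$$\delta\preceq\|\psi\|_T^{2^k}=\langle M^2f_b,\psi^\sharp\rangle=\langle Kf_b,K\eta\rangle\le\|K\eta\|_2 .$$
Put $\overline{K\eta}$ in position $a$ and $\eta$ in position $b$. The new value of $\Lambda$ is $\|K\eta\|_2^2$.

Next replace each of these two new functions $f$ by $(f-\mathbb Ef)/2$, which is still $(n+1)$-structured. A third position holds a function of mean zero. So the induction hypothesis shows that subtracting the means changes $\Lambda$ by $O(q^{-c})$.

Finally, treat each remaining position $a'$ in turn. Let $K'$ be the $n$-operator for the pair $(a',b)$ formed from the current functions. Replace $f_{a'}$ by $\overline{K'f_b}$, which is $(n+1)$-structured by Lemma 9. The new value of $\Lambda$ is $\|K'f_b\|_2^2$, which is at least the square of the previous absolute value. Subtract the mean and halve as before. ∎

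## 6. Proof of Theorem 1

For bounded $f_i$, $i\in I$, write $\Phi(g)=\mathbb E_x\prod_{i\in I}f_i(xg^i)$.

**Lemma 12.** *If $\mathrm P(I,T)$ holds, then $\mathbb E_{g\sim\nu_T}\big|\Phi(g)-\prod_i\mathbb Ef_i\big|^2\preceq0$.*

*Proof.* Put $f_{i,v}(x)=f_i(x)\overline{f_i(vx)}$ for $v\in G$. Then $|\Phi(g)|^2=\mathbb E_v\mathbb E_x\prod_if_{i,v}(xg^i)$. By $\mathrm P(I,T)$ and (G2),
$$\mathbb E_{\nu_T}|\Phi|^2=\mathbb E_v\prod_i\mathbb Ef_{i,v}+O(q^{-c})=\prod_i|\mathbb Ef_i|^2+O(q^{-c}).$$
Also $\mathbb E_{\nu_T}\Phi=\prod_i\mathbb Ef_i+O(q^{-c})$. Expand the square. ∎

We now complete the induction. Let $|I|\ge3$, and assume $\mathrm P(J,T)$ for all $J\subsetneq I$ and all tori $T$. By multilinearity and this hypothesis, it suffices to prove $|\Lambda_{I,T}(f)|\preceq0$ when every $f_i$ has mean zero. By Proposition 11, we may also assume that every $f_i$ is $k$-structured with respect to $T$.

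**Step 1: the torus $T_0$.** Let $f$ be one of the $f_i$. We show that $\|f\|_2\preceq0$, which suffices because $|\Lambda_{I,T_0}|\le\|f\|_2$. Put
$$\tau_{x,y}(s)=\tfrac12\big(f(xu(s)y)-\mathbb E_{s'}f(xu(s')y)\big).$$
This is a bounded function of mean zero on $\mathbb F_q$.

For $v\in\mathbb F_q$, consider the word $w_v(t)=t\,u(v)\,t^{-1}=u(\alpha(t)v)$, which has length $2$. Test the structured function $f_{w_v}$ against $\phi_v(x,t,y)=\overline{\tau_{x,y}(\alpha(t)v)}$, and average over $v$:
$$2\,\mathbb E_{x,y}\|\tau_{x,y}\|_2^2=\mathbb E_v\mathbb E\,\phi_vf_{w_v}\preceq\mathbb E_v\|\phi_v\|_{U^r(T_0)}^{2^r}=\mathbb E_{x,y}[\tau_{x,y}]_r^{2^r}.$$
The last equality uses $\tau_{xu(s'),y}(s)=\tau_{x,y}(s'+s)$. By Lemma 6, the right side is $\preceq0$.

On the other hand, (G1) gives
$$4\,\mathbb E_{x,y}\|\tau_{x,y}\|_2^2=\|f\|_2^2-\mathbb E_s\mathbb E_{x,y}f(xy)\overline{f(xu(s)y)}=\|f\|_2^2+O(q^{-1/2}).$$
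Hence $\|f\|_2\preceq0$. This proves $\mathrm P(I,T_0)$ for all bounded functions.

**Step 2: an arbitrary torus $T$.** Put
$$\Psi(g)=\mathbb E_y\Phi(y^{-1}gy)=\mathbb E_{x,y}\prod_{i\in I}f_i(xg^iy).$$
Then $\Lambda_{I,T}(f)=\mathbb E_{\nu_T}\Psi$. By (G3) and $\rho\gg1$,
$$|\Lambda_{I,T}(f)|^2\ll\rho\,\mathbb E_G|\Psi|^2+q^{-1}=\mathbb E_G1_X|\Psi|^2-\mathbb E_G(1_X-\rho)|\Psi|^2+q^{-1}.\tag{6}$$

For the first term, we use (1), Jensen's inequality, Step 1 and Lemma 12:
$$\mathbb E_G1_X|\Psi|^2\le\mathbb E_{\nu_{T_0}}|\Psi|^2\le\mathbb E_{\nu_{T_0}}|\Phi|^2\preceq0 .$$

For the second term, fix $g\in G$. The map $t\mapsto(gt)^i$ is a word on $T$ of length $i<k$. Therefore
$$\Psi(gt)=\mathbb E_{x,y}\prod_{i\in I}f_i\big(x(gt)^iy\big)$$
is an average of products of structured functions. By Lemma 4(a), the function $t\mapsto|\Psi(gt)|^2$ is structured, uniformly in $g$. Hence
$$\big|\mathbb E_G(1_X-\rho)|\Psi|^2\big|=\big|\mathbb E_g\mathbb E_{t\in T}(1_X-\rho)(gt)\,|\Psi(gt)|^2\big|\preceq\mathbb E_g\big\|(1_X-\rho)(g\,\cdot)\big\|_{U^r(T)}^{2^r}.$$
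The set $X$ is conjugation invariant, so $1_X(xty)=1_X(yxt)$. The right side is therefore the $2^r$th power of the norm in Lemma 5, and so it is $\preceq0$.

Thus (6) gives $\mathrm P(I,T)$, completing the induction.

Finally, take $I=\{0,\dots,k-1\}$. Lemma 12 now applies to every torus, with uniform constants. By the last assertion of (G3),
$$\mathbb E_{g\in G}\Big|\Phi(g)-\prod_i\mathbb Ef_i\Big|^2\preceq0 .$$
The Cauchy–Schwarz inequality gives Theorem 1. ∎
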